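\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cM{{\mathcal M}}
\newcommand\bE{{\mathbb E}}
\newcommand\bR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand{\Const}{C_\sharp}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Billiards with corners]{Billiards with corners, bounded variation and the central limit theorem without complexity bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

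\begin{abstract}
We show that every dispersing billiard with finite horizon, analytic scatterers and no cusps, in dimension $d\geq3$, has correlations $O(t^{-\frac{d-1}{d-2}+\ve})$ and satisfies the invariance principle. The scatterers may overlap, forming edges and corners, and nothing is assumed on the complexity of the singularities. The associated periodic Lorentz gas converges to a nondegenerate Brownian motion. Summable correlations and the invariance principle also hold for all volume preserving piecewise $C^2$ hyperbolic maps with properly aligned singularities. The proof rests on a Sobolev inequality, obtained by showing that an almost invariant function is close to a function of small total variation.
\end{abstract}
\maketitle

\section{Introduction}
Rates of mixing for hyperbolic systems with singularities are usually derived from one principle: expansion must prevail over cutting. For planar dispersing billiards this can be verified \cite{Yo}, even in the presence of corners \cite{DST}. In higher dimension it has become a hypothesis, namely a bound on the \emph{complexity}, the number of pieces into which the singularities of an iterate cut the neighbourhood of a point. Such a bound is assumed in \cite{Ch99,BG} for piecewise hyperbolic maps and in \cite{Ch94,BT08} for billiards. It can fail \cite{BT12}, and no dispersing billiard in dimension three or more is known to satisfy it \cite{NT}.

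Very recently Canestrari, Chen and Liverani \cite{CCL} proved exponential mixing and the central limit theorem, with no such hypothesis, for disjoint spheres in dimension three. Their argument exploits the strong expansion that accompanies a tangency. An edge cuts without expanding, and they remark that for edges and corners some complexity estimate seems unavoidable. Yet corners are hard to dispense with. Every bounded dispersing table in $\bR^d$ has them, and the simplest Lorentz gases with finite horizon in $\bR^3$ are made of overlapping spheres \cite[Section 6.2]{Sa}.

Here we prove that no complexity estimate is needed to obtain summable correlations and the invariance principle. This holds in every dimension, both for billiards with corners and for conservative piecewise hyperbolic maps. For the latter we need no bunching condition either.

Our starting point is the proposal of Bahsoun and Liverani \cite{BL} to attack these systems by means of functions of bounded variation and of smooth approximations of the invariant foliations, with control on their Jacobians. We keep both ingredients, but we neither build an anisotropic space nor follow the growth of unstable manifolds. Instead we estimate the oscillation of an almost invariant function at a scale $r$. Two nearby points can be joined by a few stable and unstable segments, and each of these is shorter at some other time. So the oscillation at scale $r$ is controlled by the oscillation at a much smaller scale. A singularity of the future is crossed by sliding along unstable leaves, and vice versa, as in the local ergodic theorem \cite{SC,LW}. This fails only near the intersections of past and future singularities, on a set of measure $O(r^2)$. The complexity affects only the size of error terms, and never competes with the expansion. The exponent two is exactly what is needed to approximate the function in $BV$. The resulting Sobolev inequality gives decay of correlations by Nash's argument \cite{Na}, applied to a Markov approximation in the spirit of \cite{BSC,Ch95}. The use of tame geometry to control the singularities of billiards goes back to \cite{BCST02}.

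The paper is organized as follows. Section \ref{sec:set} contains the main result, Theorem \ref{thm:main}, and four abstract hypotheses. From these, Section \ref{sec:sob} derives the Sobolev inequality and Section \ref{sec:stat} the statistical properties. Sections \ref{sec:fol} and \ref{sec:sing} verify the hypotheses for billiards, and Section \ref{sec:maps} for maps. Appendix \ref{app:traj} collects the estimates on billiard trajectories.

{\bf Notation.} The symbol $\Const$ denotes a positive constant depending only on the system and on the charts, and $\theta$ a constant in $(0,1)$ of the same kind. Both may change from line to line. Any further dependence is shown by subscripts, as in $C_\ve$. Norms $\|\cdot\|_p$ refer to the invariant measure.

\section{The setting and the results}\label{sec:set}
\subsection{Billiards}\label{sec:bil}
Let $d\geq 3$ and let $\Lambda\subset\bR^d$ be a lattice. The \emph{scatterers} form a locally finite, $\Lambda$-periodic family of distinct compact convex bodies in $\bR^d$. Their boundaries are real analytic, with positive definite second fundamental form. They may overlap. The table $Q$ is a connected component of the complement of their union in $\bR^d/\Lambda$, and $\widetilde Q\subset\bR^d$ is its full preimage. We assume:
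\begin{enumerate}[(B1)]
\item \emph{No cusps.} At each point of $\partial\widetilde Q$, the outer normals of the scatterers containing that point lie in an open half-space.
\item \emph{Finite horizon.} The segments contained in the closure of $\widetilde Q$ have bounded length.
\end{enumerate}
Let $X$ be the space of outgoing unit vectors on $\partial Q$, of dimension $n=2d-2$. Let $T$ be the collision map and $\mu$ its usual smooth invariant probability measure. A collision is \emph{regular} if it is transversal and involves only one scatterer. Almost every trajectory has only regular collisions. We lift trajectories to $\bR^d$ and call $O_i$ the scatterer of the $i$-th collision, so that flight $i$ goes from $O_i$ to $O_{i+1}$. The \emph{symbol} $\xi(x)$ is the pair $(O_0,O_1)$ modulo $\Lambda$.

\subsection{Piecewise hyperbolic maps}\label{sec:pw}
Let $X$ be a closed connected manifold of dimension $n\geq 3$, with a smooth volume $\mu$ of mass one. Let $S^\pm$ be finite unions of compact $C^2$ hypersurfaces with boundary, and let $T:X\setminus S^+\to X\setminus S^-$ be a $C^2$ diffeomorphism preserving $\mu$. We assume:
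\begin{enumerate}[(M1)]
\item There is a finite partition (mod $0$) into open sets $P\subset X\setminus S^+$, whose boundaries lie in finitely many compact $C^2$ hypersurfaces with boundary. Each $T|_P$ extends to a $C^2$ diffeomorphism $T_P$ on a neighbourhood of $\overline P$.
\item There are continuous fields of closed cones\footnote{Each cone has the form $\{v_1+v_2:\|v_2\|\leq\|v_1\|\}$ for its own continuous splitting and norms. Its dimension is that of the first factor.} $C^s,C^u$, of complementary dimensions $d_s,d_u$, with $C^s\cap C^u=\{0\}$. The branches $T_P|_{\overline P}$ map $C^u$ strictly inside itself, and their compositions expand its vectors at a uniform exponential rate. The same holds for $C^s$ and the inverse branches.
\item \emph{Proper alignment} \cite{LW}. Each tangent space of $S^+$ contains a \emph{stable plane}, that is, a $d_s$-dimensional subspace of $C^s$. Each tangent space of $S^-$ contains an unstable plane.
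\end{enumerate}
We refine the partition so that its elements are small enough, and let $\xi(x)$ be the element containing $x$.

Examples are the coupled sawtooth maps $y'=y+\nabla W(x)$, $x'=x+y'$ on $\mathbb T^{2k}$. Here $W$ is $C^3$ up to the boundary, with $D^2W\geq b>0$, on each of finitely many polytopes, and the coupling may be strong and discontinuous. For $C^u$ and $C^s$ take the unions of the planes $dy=B\,dx$ and $dx=-B'dy$, with $B,B'$ symmetric, $\frac b{2+b}\leq B\leq 2$ and $-\frac14\leq B'\leq\frac2b$.

\subsection{Statistical properties}
In both cases let $\xi_j=\xi\circ T^j$, let $\cA[i,j]$ be the $\sigma$-algebra generated by $\xi_i,\dots,\xi_j$, and set $\cA_m=\cA[-m,m]$. A bounded function $\vf$ is \emph{admissible} if $\|\vf-\bE(\vf|\cA_m)\|_1$ decays exponentially in $m$. H\"older functions and bounded functions of bounded variation are admissible.\footnote{For billiards we mean restrictions of such functions on the manifolds $\partial O\times\bS^{d-1}$.}

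\begin{thm}\label{thm:main}
Let $(X,\mu,T)$ be as in Section \ref{sec:bil} or in Section \ref{sec:pw}, and set $\alpha=\frac n{n-2}>1$. For billiards, $\alpha=\frac{d-1}{d-2}$. Let $\ve>0$.
\begin{enumerate}
\item For all $E\in\cA(-\infty,0]$, $F\in\cA[0,\infty)$ and $t\geq1$,
\[
|\mu(E\cap T^{-t}F)-\mu(E)\mu(F)|\leq C_\ve t^{-\alpha+\ve}.
\]
\item If $\vf,\psi$ are admissible, then $\int\psi\,\vf\circ T^t\,d\mu-\int\psi\,d\mu\int\vf\,d\mu=O(t^{-\alpha+\ve})$.
\item If $\vf$ is admissible with zero mean, then $s\mapsto t^{-1/2}\sum_{k<st}\vf\circ T^k$ converges in law to a Brownian motion of variance $\sum_{k\in\mathbb Z}\int\vf\,\vf\circ T^k\,d\mu$.
\item In the billiard case suppose that $\widetilde Q$ is connected. Let $q(t)\in\bR^d$ be the position at time $t$, with initial condition uniformly distributed on a fundamental domain of $\widetilde Q\times\bS^{d-1}$. Then $s\mapsto t^{-1/2}q(st)$ converges in law to a Brownian motion with positive definite covariance.
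\end{enumerate}
\end{thm}
\begin{proof}
The hypotheses (H1)--(H4) below, and the admissibility of H\"older and $BV$ functions, are established in Sections \ref{sec:fol}--\ref{sec:maps}. Given these, (1) is Proposition \ref{prop:mix}, (2) and (3) are Lemma \ref{lem:clt}, and (4) is Lemma \ref{lem:lorentz}.
\end{proof}

\begin{rem}
Ergodicity and mixing are conclusions here, not assumptions. We do not prove exponential mixing, and we do not claim that $\alpha$ is optimal. For disjoint spheres in dimension three the rate of \cite{CCL} is better. Invariance of the volume is used throughout, whereas analyticity is used only to ensure that the singularities are subanalytic.
\end{rem}

\subsection{Four hypotheses}
Let $V\subset\bR^n$ be an open cube centred at the origin. A \emph{chart} is an injection $\pi:4V\to X$, defined almost everywhere, such that $\mu(\pi E)/\Leb(E)$ is bounded above and below. We identify $x$ with $\pi(x)$. Fix finitely many charts and a small $r_0$. In each chart consider the measure on pairs
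\[
d\lambda_r=r^{-n}\,\mathbf 1_{\{x\in2V,\ |x-y|\leq r\}}\,dx\,dy,\qquad r\leq r_0 .
\]
We require that there exist constants $A,N$ and $\theta\in(0,1)$ with the following properties.
\begin{enumerate}[(H1)]
\item Let $X_0=\bigcup_\pi\pi(V)$. For almost every $x$, one of $x,\dots,T^{N-1}x$ lies in $X_0$. Moreover $\mu(X_0\cap T^{-1}X_0)>0$, and the graph joining $\pi$ to $\pi'$ when $\mu(\pi V\cap\pi'V)>0$ is connected.
\item For each $\vartheta\in(0,\frac14)$ there is a set $\cJ_\vartheta$ of at most $A$ integers such that the following holds for all small enough $r$. After discarding a set of $\lambda_r$-measure at most $C_\vartheta r^2$, each pair $(x,y)$ can be completed, possibly at random, to a chain $x=z_0,z_1,\dots,z_4=y$ in its chart, so that:
\begin{enumerate}[(i)]
\item the image of $\lambda_r$ under each $z_i$ is at most $A\Leb$;
\item for each $i<4$ there are $j\in\cJ_\vartheta$ and a chart in which $T^jz_i$ and $T^jz_{i+1}$ lie in $2V$, at distance at most $\vartheta r$.
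\end{enumerate}
\item Let $m\geq1$ and $r\leq r_0$. After discarding a set of $\lambda_r$-measure at most $A^mr$, to each pair $(x,y)$ one can assign a point $z$ with the symbols of $x$ at times $1,\dots,m$ and those of $y$ at times $-m,\dots,-1$. The image of $\lambda_r$ under $z$ is at most $A\Leb$.
\item Let $x,y$ have law $\mu$ and be conditionally independent given $\cA_m$.\footnote{That is, choose a word $\xi_{-m},\dots,\xi_m$ according to $\mu$, and then choose $x,y$ independently in its cylinder.} Outside an event of probability $A\theta^m$ one can define a point $z$ with the symbols of $y$ on $[-3m,m]$ and those of $x$ on $[-m,3m]$. The law of $z$ is at most $(1+A\theta^m)\mu$.
\end{enumerate}
The essential point is that in (H2) the constant $A$ does not depend on $\vartheta$, while $C_\vartheta$ is arbitrary.

\section{A Sobolev inequality}\label{sec:sob}
In this section we assume (H1)--(H3). Let $p=\frac n{n-1}$.

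\begin{prop}\label{prop:sob}
For each $\ve>0$ there is $C_\ve$ with the following property. Let $m\geq1$ and $\delta\in(0,\frac12)$. Let $g_k$, $|k|\leq C_\ve(m+|\ln\delta|)$, be complex $\cA_m$-measurable functions such that
\[
|g_k|\leq1,\qquad \int g_0\,d\mu=0,\qquad\|g_{k+1}-g_k\circ T\|_2\leq\delta .
\]
Then $\|g_0\|_p\leq C_\ve e^{\ve m}\delta^{1-\ve}$.
\end{prop}

We first bound the oscillation at each scale. Given $\eta\in(0,1]$, define the pseudometric $\Delta_k(x,y)=\min\{|g_k(x)-g_k(y)|,\eta\}$. Let $D_k(r)$ be the maximum over the charts of $\int\Delta_k^2\,d\lambda_r$.

\begin{lem}\label{lem:osc}
For $|k|\leq N$ and $\delta\leq r\leq r_0$ we have $D_k(r)\leq C_\ve e^{\ve m}\delta^{-\ve}(\delta^2+\eta^2r^2)$.
\end{lem}
\begin{proof}
Let $\nu$ be a measure on pairs of points of $2V$ at distance at most $r/2$, with both marginals at most $a\Leb$. Then
\begin{equation}\label{eq:coupling}
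\int \Delta_k^2\,d\nu\leq\Const aD_k(r).
\end{equation}
Indeed, given $(x,y)$, choose $u$ uniformly in the ball $B(x,r/2)$. The laws of $(x,u)$ and $(y,u)$ are both at most $\Const a\lambda_r$, and the triangle inequality applies.

Next, summing the hypothesis along the orbit gives
\begin{equation}\label{eq:tele}
\|g_k-g_{k-j}\circ T^j\|_2\leq|j|\delta .
\end{equation}
Apply the triangle inequality along the chains of (H2). On each link replace $g_k$ with $g_{k-j}\circ T^j$, where $j$ is given by (ii). By (i) and \eqref{eq:tele} this costs at most $C_\vartheta\delta^2$. Since $T$ preserves $\mu$, for each $j$ and each target chart the pairs $(T^jz_i,T^jz_{i+1})$ have marginals at most $\Const A\Leb$, so \eqref{eq:coupling} applies. The discarded pairs contribute at most $C_\vartheta\eta^2r^2$. Hence
\begin{equation}\label{eq:rec}
D_k(r)\leq A_1\max_{j\in\cJ_\vartheta}D_{k-j}(2\vartheta r)+C_\vartheta(\delta^2+\eta^2r^2),
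\end{equation}
with $A_1\geq2$ independent of $\vartheta$. As $D_k\leq\Const\eta^2$, after increasing $C_\vartheta$ this holds for all $r\leq r_0$.

To stop the iteration we use (H3) with $2m+1$ in place of $m$. The function $g_{k-m-1}\circ T^{m+1}$ has the same value at $x$ and $z$, and $g_{k+m+1}\circ T^{-m-1}$ has the same value at $z$ and $y$. By \eqref{eq:tele},
\begin{equation}\label{eq:base}
D_k(r')\leq\Const m^2\delta^2+\eta^2A^{2m+1}r'.
\end{equation}
Iterate \eqref{eq:rec} $s$ times, where $s$ is the first integer with $r'=(2\vartheta)^sr\leq\delta^2A^{-2m-1}$, and then apply \eqref{eq:base}. Since $\delta\leq r$,
\[
D_k(r)\leq C_\vartheta A_1^s\,m^2(\delta^2+\eta^2r^2),\qquad s\leq1+\Const\frac{m+|\ln\delta|}{|\ln2\vartheta|}.
\]
Choosing $\vartheta$ small proves the Lemma. Only indices of size at most $C_\vartheta(m+|\ln\delta|)$ have been used.
\end{proof}

The next Lemma does not involve the dynamics.

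\begin{lem}\label{lem:bv}
Let $|g|\leq1$ on $3V$, $a\geq1$ and $\delta\in(0,\frac12)$. Suppose that
\[
\lambda_r\{|g(x)-g(y)|\geq\delta/r\}\leq ar^2\quad\text{for all }r\in[\delta,r_0].
\]
Then there is $u\in BV(V)$ with $|Du|(V)+\|g-u\|_{L^2(V)}\leq\Const a\delta|\ln\delta|$. Consequently $\|g-c\|_{L^p(V)}\leq\Const a\delta|\ln\delta|$ for some constant $c$.
\end{lem}
\begin{proof}
We may assume that $\delta$ is small. Let $E_r$ be the set of $x\in V$ such that the points $y\in B(x,r)$ with $|g(x)-g(y)|\geq\delta/r$ have measure at least $\frac13\Leb B(0,r/2)$. For $r>r_0$ set $E_r=V$. Then $\Leb E_r\leq\Const ar^2$. If $x,x'\in V\setminus E_r$ and $|x-x'|\leq r/2$, then some $y\in B(x,r/2)$ is good for both. Thus
\begin{equation}\label{eq:lip}
|g(x)-g(x')|\leq2\delta/r .
\end{equation}

Divide $V$ dyadically, and let $r_i$ be four times the diameter of the cubes of level $i$. Stop at the level $i_*$ with $r_{i_*}\in[\delta,2\delta)$. Put $Z_i=\bigcup_{i\leq j\leq i_*}E_{r_j}$. These sets decrease with $i$, $Z_0=V$, and $\Leb Z_i\leq\Const ar_i^2$. Call a cube of level $i$ \emph{bad} if it is contained in $Z_i$. There are at most $\Const ar_i^{2-n}$ such cubes. In each of the other cubes of level $i$ choose a point outside $Z_i$, and denote it by $y_i(x)$ for every $x$ in that cube.

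Let $i(x)-1$ be the \emph{finest} level at which the cube containing $x$ is bad. Set $u(x)=g(y_{i(x)}(x))$ if $i(x)\leq i_*$, and $u(x)=0$ otherwise. For $i(x)\leq j<i_*$, both $y_j(x)$ and $y_{j+1}(x)$ lie outside $Z_{j+1}$, and their distance is at most $r_{j+1}/2$. Summing \eqref{eq:lip} gives
\begin{equation}\label{eq:vert}
|u(x)-g(y_j(x))|\leq4\delta/r_j\qquad\text{for }i(x)\leq j\leq i_* .
\end{equation}

The function $u$ is constant on the cubes of level $i_*$. Let $x,x'$ lie in two such cubes with a common face, and let $j=i(x)\geq i(x')$. If $j\leq i_*$, then \eqref{eq:lip} and \eqref{eq:vert} give $|u(x)-u(x')|\leq10\delta/r_j$. The jump vanishes if $x,x'$ lie in the same cube of level $j$, since then $i(x')=j$. So the jumps with a given $j$ occur on the boundaries of children of bad cubes of level $j-1$. If $j=i_*+1$, the jump is at most $1$ and occurs on the boundary of a bad cube of level $i_*$. Therefore
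\[
|Du|(V)\leq\Const\sum_{j\leq i_*}ar_j^{2-n}\cdot r_j^{n-1}\cdot\frac\delta{r_j}+\Const a\delta\leq\Const a\delta|\ln\delta| .
\]
If $x\in Z_{j-1}\setminus Z_j$, then $i(x)\leq j$, and \eqref{eq:lip}, \eqref{eq:vert} give $|g(x)-u(x)|\leq6\delta/r_j$. Thus
\[
\|g-u\|_{L^2(V)}^2\leq\sum_{j=1}^{i_*}36\,\delta^2r_j^{-2}\Leb Z_{j-1}+4\Leb Z_{i_*}\leq\Const a\delta^2|\ln\delta|.
\]
The last claim follows from the Sobolev--Poincar\'e inequality in $BV(V)$, since $p\leq2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sob}]
Lemma \ref{lem:osc} with $\eta=\delta/r$ gives the hypothesis of Lemma \ref{lem:bv}, with $a=C_\ve e^{\ve m}\delta^{-\ve}$. So, for $|k|\leq N$, the function $g_k$ is within $\beta=C_\ve e^{\ve m}\delta^{1-2\ve}$ of a constant in $L^p(\pi V)$, for each chart $\pi$. The graph in (H1) is connected, hence $\|g_k-c_k\|_{L^p(X_0)}\leq\Const\beta$ for a single constant $c_k$. Comparing $g_k$ with $g_{k-1}\circ T$ on $X_0\cap T^{-1}X_0$ gives $|c_k-c_{k-1}|\leq\Const\beta$. Almost every point lies in some $T^{-j}X_0$ with $0\leq j<N$, so \eqref{eq:tele} yields $\|g_0-c_0\|_p\leq\Const\beta$. Finally $|c_0|\leq\Const\beta$, because $g_0$ has zero mean.
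\end{proof}

\section{On the statistical properties}\label{sec:stat}
We now assume (H1)--(H4). Write $Uf=f\circ T$ and $P_j=\bE(\,\cdot\,|\cA(-\infty,j])$. For a given $m$ set
\[
\Pi=\bE(\,\cdot\,|\cA_m),\qquad\cM=\Pi U .
\]
On $L^2(\cA_m)$ the adjoint of the Markov operator $\cM$ is $\cM^*=\Pi U^{-1}$.

\begin{lem}\label{lem:markov}
If $f$ is $\cA[-m,\infty)$-measurable and $|f|\leq1$, then for all $t\geq0$
\[
\|P_mU^tf-\cM^t\Pi f\|_1\leq\Const(t+1)\theta^m .
\]
\end{lem}
\begin{proof}
Let $\psi$ and $h$ be bounded by $1$, and measurable for $\cA[-3m,m]$ and $\cA[-m,3m]$ respectively. In the notation of (H4), $\int\psi\,\Pi h\,d\mu=\bE[\psi(y)h(x)]$, and $\psi(y)h(x)=\psi(z)h(z)$ whenever $z$ is defined. Hence $|\int\psi(h-\Pi h)\,d\mu|\leq\Const\theta^m$.

Fix a symbol $s$ and set $f_j=\mu(\xi_1=s\,|\,\cA[-j,0])$. Taking $h=\mathbf 1_{\{\xi_{m+1}=s\}}$ we get $\|f_{4m}-f_{2m}\|_1\leq\Const\theta^m$. Doubling $m$ repeatedly gives $\|f_\infty-f_j\|_1\leq\Const\theta^{j/2}$ for all $j$.

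Now let $h_j=\bE(f|\cA[-m,j])$ for $j\geq m$. Splitting $h_{j+1}$ according to the value of $\xi_{j+1}$, we obtain $\|P_jh_{j+1}-h_j\|_1\leq\Const\theta^{(j+m)/2}$. Apply $P_m$ and sum over $j\geq m$. This gives $\|P_mf-\Pi f\|_1\leq\Const\theta^m$, which is the case $t=0$. The general case follows by induction, since $P_mU=P_mUP_m$ and $Uh$ is $\cA[-m,\infty)$-measurable whenever $h$ is $\cA_m$-measurable.
\end{proof}

\begin{prop}\label{prop:mix}
Statement (1) of Theorem \ref{thm:main} holds.
\end{prop}
\begin{proof}
Let $t$ be large, and choose $m=O(\ln t)$ with $t\theta^m\leq t^{-\alpha}$. Let $h$ be $\cA_m$-measurable, with zero mean and $|h|\leq1$. Set $g_k=\cM^kh$ and $a_k=\|g_k\|_2^2$. As $\Pi$ is an orthogonal projection,
\[
\|g_{k+1}-g_k\circ T\|_2^2=a_k-a_{k+1}.
\]
Suppose that $a_s\leq t^{-\beta}$ for some $s$ and some $\beta\in[0,\alpha]$. Divide $[s,s+t]$ into blocks of length $C_\ve\ln t$. On one of them $a_k$ decreases by at most $\delta^2=C_\ve't^{-\beta-1}\ln t$. Proposition \ref{prop:sob} applies at the centre $k$ of this block. Since $|g_k|\leq1$ and $p\leq2$,
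\[
a_{s+t}\leq a_k\leq\|g_k\|_p^p\leq t^{-\frac p2(\beta+1)+\Const\ve}.
\]
The map $\beta\mapsto\frac p2(\beta+1)$ is a contraction with fixed point $\frac p{2-p}=\alpha$. Start from $\beta=0$ and iterate. After renaming $\ve$, we find $J=J_\ve$ such that $\|\cM^{Jt}h\|_2^2\leq t^{-\alpha+\ve}$ for all large $t$. The same bound holds for $\cM^*$, by applying Proposition \ref{prop:sob} to the sequence $(\cM^*)^kh$ read backwards.

Let $\psi=\mathbf 1_E-\mu(E)$ and $f=\mathbf 1_F-\mu(F)$. For $t'\in[2Jt,2J(t+1)]$, Lemma \ref{lem:markov} gives
\[
\Big|\int\psi\,U^{t'}f\,d\mu\Big|\leq\|(\cM^*)^{Jt}\Pi\psi\|_2\,\|\cM^{Jt}\Pi f\|_2+C_\ve t^{-\alpha}\leq C_\ve t^{-\alpha+\ve}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:clt}
Statements (2) and (3) of Theorem \ref{thm:main} hold.
\end{lem}
\begin{proof}
Statement (1) extends from indicators to bounded functions, by integrating over their level sets. Replacing $\vf,\psi$ with their conditional expectations on $\cA_{\lfloor t/4\rfloor}$ proves (2). In particular $T$ is mixing, since Lipschitz functions are admissible. In the same way, if $\vf$ is admissible with zero mean, then
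\begin{equation}\label{eq:past}
\|P_0U^t\vf\|_1=O(t^{-\alpha+\ve}),\qquad\text{hence}\qquad\|P_0U^t\vf\|_2^2=O(t^{-\alpha+\ve}).
\end{equation}
Let $\vf_k=(P_0-P_{-1})U^k\vf$. By orthogonality, $\sum_{k\geq t}\|\vf_k\|_2^2=\|P_0U^t\vf\|_2^2$. As $\alpha>1$, the Cauchy--Schwarz inequality on dyadic blocks gives $\sum_{k\geq0}\|\vf_k\|_2<\infty$. For $k<0$ the norms decay exponentially, because $\vf$ is admissible.

So Hannan's condition holds: $\vf=\sum_j(P_j-P_{j-1})\vf$ in $L^2$, and $\sum_k\|\vf_k\|_2<\infty$. Under this condition \cite{Ha,DMV}, the Birkhoff sums of $\vf$ up to time $t$ differ uniformly by $o(\sqrt t)$, in $L^2$, from those of the martingale difference
\begin{equation}\label{eq:mart}
\widehat\vf=\sum_{k\in\mathbb Z}\vf_k .
\end{equation}
The invariance principle follows, also for vector valued $\vf$. The variance is $\|\widehat\vf\|_2^2$, and it equals the sum of the correlations since these are summable.
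\end{proof}

The idea of passing to a larger torus in the next proof comes from \cite{Ch94,CCL}, where it is used to produce periodic orbits.

\begin{lem}\label{lem:lorentz}
Statement (4) of Theorem \ref{thm:main} holds.
\end{lem}
\begin{proof}
Label the scatterers by $\ell(O)\in\Lambda$, in such a way that $\ell(O+\ell')=\ell(O)+\ell'$. Set $\kappa=\ell(O_0)-\ell(O_{-1})$. This is a function of $\xi_{-1}$, and it has zero mean by time reversal. The position at the $k$-th collision differs by a bounded amount from $\sum_{j<k}\kappa\circ T^j$. By Lemma \ref{lem:clt} these sums satisfy the invariance principle, and this remains true for any initial law absolutely continuous with respect to $\mu$ \cite{Zw}. By the ergodic theorem, the number of collisions up to time $t$ is asymptotic to a constant times $t$. Convergence to a Brownian motion follows.

Suppose that $\vf=\la e,\kappa\ra$ has zero variance for some $e\neq0$. By \eqref{eq:past}, the series $\chi=\sum_{k\geq1}P_0U^k\vf$ converges in $L^1$. By \eqref{eq:mart}, $0=\widehat\vf=\vf+\chi-\chi\circ T^{-1}$. That is, $\la e,\ell(O_0)\ra+\chi$ is constant along lifted trajectories.

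By Lemma \ref{lem:markov}, the function $P_0U^k\vf=U^{-m}P_mU^{k+m}\vf$ is within $\Const(k+m)\theta^m$, in $L^1$, of an $\cA_{2m}$-measurable function. Truncating the series at $k=\theta^{-m/3}$, we find real $\cA_m$-measurable functions $\chi_m$ that converge to $\chi$ exponentially fast in $L^1$.

Let $\zeta>0$ be small and let $\Lambda^*$ be the dual lattice. By Dirichlet's theorem there are $s'\leq C_e\zeta^{-d}$ and $\omega'\in\Lambda^*\setminus\{0\}$ with $|s'e-\omega'|\leq\zeta$. Divide both by the least power of two that takes $\omega'$ out of $\Lambda^*$. We obtain $s\leq s'$ and $\omega\in\frac12\Lambda^*\setminus\Lambda^*$ with $|se-\omega|\leq\zeta$.

The table $\widetilde Q/2\Lambda$ is connected, so it satisfies our hypotheses. On its phase space consider
\[
g=\exp\big(2\pi i\,[\la\omega,\ell(O_0)\ra+s\chi_m]\big).
\]
This function is $\cA_m$-measurable and has modulus one. It has zero mean, because a deck translation changes its sign. For a suitable $m=O(|\ln\zeta|)$ we have $\|g-g\circ T\|_2\leq\Const\zeta$. Proposition \ref{prop:sob}, with all the $g_k$ equal to $g$ and $\ve$ small, gives $1=\|g\|_p=O(\zeta^{1/2})$. This is absurd.
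\end{proof}

\section{Finite time foliations for billiards}\label{sec:fol}
\subsection{Charts}
Along a regular trajectory, let $q_i$ be the collision points, $n_i$ the outer normals and $v_i$ the outgoing velocities. Let $c_i=\la v_i,n_i\ra$ be the \emph{cosines} and $\tau_i$ the flight lengths.

By (B1) and the theorem of Burago, Ferleger and Kononenko \cite{BFK}, the number of collisions in a time interval of length one is uniformly bounded. Compactness gives two consequences. First, by (B2), over any sufficiently long time interval the total turning $\sum|v_i-v_{i-1}|=\sum2c_i$ is bounded below. So one of the cosines is at least some constant $c_*>0$. Second, any unit time interval contains a straight segment of definite length. This segment has a point at a definite distance from the scatterers, since their boundaries contain no segments.

Let $Q_0\subset Q$ be a compact connected set containing all such points, as well as a point on each of two consecutive flights of some regular trajectory. Choose $N$ so that any $N$ consecutive flights include one that meets $Q_0$. We also require that any $N$ consecutive collisions include two with cosine at least $c_*$, separated by a time at least one.

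Given $(q,e)\in Q_0\times\bS^{d-1}$, consider the phase points $(q+a,v)$ with $a\perp e$ and $v$ close to $e$. Let $b$ be the projection of $v$ on $e^\perp$. We use $x=(a,b)\in4V$ as coordinates, and $\pi(x)$ is the preceding collision. Then $\mu$ is a constant multiple of $da\,db$. We take $V$ so small that $\la v,e\ra\geq\frac12$ and that all the points $q+a$ are at distance at least some $\rho_0>0$ from the scatterers. By (B2) we may also assume that no flight crosses a chart twice. Short flow boxes over finitely many of the sets $V$ cover the connected set $Q_0\times\bS^{d-1}$. This proves (H1).

\subsection{Leaves}
Let $S_j^+\subset4V$ be the relatively closed set of points for which one of the collisions $1,\dots,j$ is not regular. For $x\notin S_j^+$, prolong flight $j$, ignoring all obstacles, until it meets the hypersurface $\{\dist(\cdot,O_j)=1\}$. Call $a^+(x)$ the meeting point. By convexity the prolonged flight has length in $[1,\Const]$, and the angle at $a^+$ is bounded below.

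The \emph{stable leaves of order $j$} are the connected components of the level sets of $a^+$. Locally they are graphs over $a$, with $db=-H^+da$, and we write $dx=w^+\,da\,da^+$. Time reversal defines $S^-_j$, $a^-$, $w^-$ and the unstable leaves, on which $db=H^-da$. All the statements below have unstable counterparts. Since $da^\pm$ vanishes on the corresponding leaves,
\begin{equation}\label{eq:jac}
dx=\frac{w^+w^-}{\det(H^++H^-)}\,da^+da^- .
\end{equation}
The next three Lemmata are proved in Appendix \ref{app:traj}.

\begin{lem}\label{lem:ric}
There is $\gamma>0$ with the following properties. Let $x\notin S_j^+$ have cosines $c_1,\dots,c_j\geq c$.
\begin{enumerate}[(a)]
\item The matrix $H^+$ is symmetric, and $\Const^{-1}\leq H^+\leq\Const$.
\item If $x$ moves along its leaf with unit speed, then the crossing of flight $i<j$ with any chart moves with speed at most $\Const e^{-\gamma i}$.
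\item In the same motion, $H^+$ and $\ln w^+$ vary with speed at most $\Const j^{\Const}c^{-3/2}$.
\item Let $y\notin S_j^+$ also have cosines at least $c$. Suppose that $x$, $y$ hit the same scatterers up to collision $l<j$, and that their initial conditions, collision points and velocities up to then differ by at most $\epsilon$. Then $\|H^+(x)-H^+(y)\|\leq\Const j^{\Const}c^{-1}(\epsilon+e^{-\gamma l})$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:cos}
For $x\notin S_j^+$ and $1\leq i\leq j$ we have $c_i^2\geq\Const^{-1}\dist(x,S_j^+\cup\partial(4V))$.
\end{lem}

\begin{lem}\label{lem:two}
Let two regular trajectories hit the same scatterers $O_i$ for $|i|\leq m$, and let the cosines of one of them be at least $c$ for these $i$. Then their collision points and velocities differ by at most $\Const\theta^mc^{-1/2}$ for $|i|\leq m/2$. Moreover, a regular trajectory is determined by a finite sequence of scatterers together with the corresponding points $a^-,a^+$.
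\end{lem}

\begin{defin}
A point $x=(a,b)$ has a \emph{$(j,\rho)$-good stable leaf} if its stable leaf of order $j$ contains a graph over $B(a,\rho)$, through $x$, on which $c_1,\dots,c_j\geq\sqrt\rho$.
\end{defin}

By Lemma \ref{lem:ric}(c), $H^+$ and $\ln w^+$ have Lipschitz constant $\Const j^{\Const}\rho^{-3/4}$ on such a graph. We call $\rho$ \emph{small for $j$} if $\rho\leq\Const^{-1}j^{-\Const}$, with constants such that $w^+$ varies by a factor at most $2$ on the graph.

\begin{lem}\label{lem:leaf}
Let $\rho\leq\Const^{-1}$, and consider points of $3V$.
\begin{enumerate}[(a)]
\item If $\dist(x,S_j^+)\geq\Const\rho$, then $x$ has a $(j,\rho)$-good stable leaf.
\item The points without a $(j,\rho)$-good stable leaf have measure at most $\Const j\rho$.
\item Let $x$ have a $(j,\rho)$-good stable leaf, let $y$ have a $(j',\rho)$-good unstable leaf, and let $|x-y|\leq r\leq\rho/\Const$. Then the two leaves meet at a point $[x,y]$ within $\Const|x-y|$ of $x$. If $\rho$ is small for $j$ and $j'$, the image of $r^{-n}dx\,dy$ on such pairs under $(x,y)\mapsto[x,y]$ is at most $\Const\Leb$.
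\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from Lemma \ref{lem:ric}(a) and Lemma \ref{lem:cos}.

For (b), exclude $x$ if $x$ itself, or a crossing of one of its flights $i<j$ with some $\pi(V)$, is within $C\rho$ of $S_N^+$. Here $C$ is a large constant. The $C\rho$-neighbourhood of $S_N^+$ has measure $O(\rho)$, by Lemma \ref{lem:align} and \eqref{eq:tame} below. By invariance we have excluded a set of measure $O(j\rho)$. Now move a remaining point along its leaf, above a segment of length $\rho$. By Lemma \ref{lem:ric}(b) all these crossings stay at distance at least $C\rho/2$ from $S_N^+$. Each collision $1,\dots,j$ is among the $N$ that follow one of them. So the leaf cannot end, and Lemma \ref{lem:cos} bounds the cosines.

In (c) the leaves are graphs $b=b^\pm(a)$, and the derivative of $b^--b^+$ is uniformly positive definite. This gives the intersection point $z$. The map $(x,y)\mapsto(z,a_x,a_y)$ is injective, and by \eqref{eq:jac}
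\[
dx\,dy=\frac{w^+(x)w^-(y)}{w^+(z)w^-(z)}\det(H^++H^-)(z)\,dz\,da_x\,da_y\leq\Const\,dz\,da_x\,da_y .
\]
Given $z$, the pair $(a_x,a_y)$ ranges in a set of measure at most $\Const r^n$.
\end{proof}

\subsection{Symbols}
\begin{lem}
Billiards satisfy (H3) and (H4). H\"older functions and bounded $BV$ functions are admissible.
\end{lem}
\begin{proof}
Take $A$ large. In (H3) we may discard everything unless $r\leq\Const A^{-m}$. In that case apply Lemma \ref{lem:leaf}(b),(c), with $j=j'=m+1$ and $\rho=\Const r$, and take $z=[x,y]$.

For (H4) we may assume that $m$ is large. Choose $\theta_1<1$ with $\theta_1^4\geq\max\{\theta,e^{-\gamma/4}\}$, where $\theta$ is as in Lemma \ref{lem:two}, and put $\rho=\theta_1^m$. Consider leaves whose orders are such that they involve exactly the collisions $-3m,\dots,3m+1$. Discard the pair $(x,y)$ if one of the flights $0,\dots,N$ of $x$ or $y$ crosses some $\pi(3V)$ at a point lacking a good stable or unstable leaf of radius $\rho$. By Lemma \ref{lem:leaf}(b) this event has probability $O(m\rho)$.

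For the remaining pairs, Lemma \ref{lem:two} shows that the collision data of $x$ and $y$ differ by $O(\rho^3)$ for $|i|\leq m/2$. One of the first $N$ flights of $x$ crosses some $\pi(V)$, and the same flight of $y$ crosses that chart within $O(\rho^3)$. In this chart form $z=[x,y]$ and $z'=[y,x]$, and regard them as points of $X$ by going back to flight $0$. The point $z$ has the required symbols.

By Lemma \ref{lem:two} we can use as coordinates the word $O_{-3m},\dots,O_{3m+1}$, modulo $\Lambda$, and the points $a^\pm$. In these coordinates $\mu$ has a density $w$, given up to normalization by \eqref{eq:jac}. The map $(x,y)\mapsto(z,z')$ exchanges the two futures $(O_{m+2},\dots,O_{3m+1},a^+)$. So it is injective, it preserves the reference measure, and it does not change the central word. By Lemma \ref{lem:ric}(c), the values of $H^+$ and $\ln w^+$ at $z,z'$ are within $O(\rho)$ of those at $x,y$ respectively. The values of $H^-$ and $\ln w^-$ at $z,z'$ are within $O(\rho)$ of those at $y,x$. By Lemma \ref{lem:ric}(d), with $l=\lceil m/4\rceil$, also $H^\pm(x)-H^\pm(y)=O(\rho)$. Hence
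\[
w(x)w(y)=(1+O(\rho))\,w(z)w(z').
\]
Thus the law of $(z,z')$ is at most $1+O(\rho)$ times the law of $(x,y)$. This proves (H4).

Finally, $\|\vf-\bE(\vf|\cA_m)\|_1\leq\bE|\vf(x)-\vf(y)|$. If $\vf$ is H\"older, or bounded and $BV$, its mollification at scale $\rho$ has Lipschitz constant $O(\rho^{-1})$, and differs from $\vf$ in $L^1$ by a positive power of $\rho$. Since $x$ and $y$ are $O(\rho^3)$-close outside an event of probability $O(m\rho)$, the function $\vf$ is admissible.
\end{proof}

\section{On the singularities}\label{sec:sing}
\subsection{Aligned sets}
By \emph{definable} we mean globally subanalytic \cite{DM}. For fixed $j$, the sets $S_j^\pm$ and the functions $H^\pm$ are definable. We use $C^1$ cell decomposition and the following uniform bounds \cite{DM,YC,LP}. Let $Y$ range in a definable family of subsets of a fixed cube of $\bR^n$, of dimension at most $k$. Then the intersections of $Y$ with lines have a bounded number of components, and
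\begin{equation}\label{eq:tame}
\cH^k(Y\cap B(x,r))\leq Cr^k,\qquad\Leb\{\dist(\cdot,Y)\leq r\}\leq Cr^{n-k}\quad(r\leq1),
\end{equation}
where $C$ depends only on the family and $\cH^k$ is Hausdorff measure.

Write covectors as $\nu=\nu_a\,da+\nu_b\,db$. If $\nu$ annihilates a plane $db=-H\,da$, with $H$ as in Lemma \ref{lem:ric}(a), then $\nu_a=H\nu_b$. So $\la\nu_a,\nu_b\ra\geq2\sigma|\nu|^2$ for a constant $\sigma>0$, which we fix.

\begin{defin}
Let $Y\subset4V$ be definable. Let $\Sigma^\pm(Y)$ be the set of points of $\overline Y$ near which $\overline Y$ is not a $C^1$ hypersurface whose unit conormals satisfy $\pm\la\nu_a,\nu_b\ra\geq\sigma$. We call $Y$ \emph{$\pm$-aligned} if $\dim\Sigma^\pm(Y)\leq n-2$.
\end{defin}
By cell decomposition, a finite union of $+$-aligned sets is $+$-aligned.

\begin{lem}\label{lem:align}
The set $S_j^\pm$ is $\pm$-aligned. In particular it has dimension at most $n-1$.
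\end{lem}
\begin{proof}
Decompose $S^+_j$ into $C^1$ cells on which the scatterers and the type of the first non-regular collision are fixed, and its position $q_*$ is $C^1$. Let $v$ be the incoming velocity. To a tangent vector of the chart associate the transversal displacement $J\in v^\perp$ of the incoming ray at $q_*$. This linear map is onto. Its kernel is the plane of variations that focus at $q_*$, which has the form $db=-H\,da$, with $H$ as in Lemma \ref{lem:ric}(a) (see Appendix \ref{app:traj}).

For vectors tangent to the cell, $J$ is the projection of the variation of $q_*$. At a tangency, both this variation and $v$ are orthogonal to the normal, hence so is $J$. At a corner, $q_*$ ranges in the intersection of two distinct connected analytic hypersurfaces, which has dimension at most $d-2$. In both cases $J$ stays in a hyperplane of $v^\perp$. So the tangent space of the cell lies in a hyperplane that contains the plane $db=-H\,da$.
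\end{proof}

\begin{lem}\label{lem:double}
Let $Y^\pm$ range in definable families of $\pm$-aligned sets. The points within $r$ of both $Y^+$ and $Y^-$ have measure at most $Cr^2$, where $C$ depends only on the families.
\end{lem}
\begin{proof}
By \eqref{eq:tame} we may ignore the points within $r$ of $\Sigma^+(Y^+)\cup\Sigma^-(Y^-)$. Let $f^\pm=\dist(\cdot,Y^\pm)$. At almost every remaining point, $\nabla f^\pm$ is a unit conormal to $Y^\pm$ at the nearest point. The two cones of conormals are closed, symmetric and meet only at the origin. Hence $|\nabla f^+\wedge\nabla f^-|\geq\Const^{-1}$. By the coarea formula the measure in question is at most
\[
\Const\int_0^r\!\!\int_0^r\cH^{n-2}\{f^+=s,\ f^-=s'\}\,ds\,ds'.
\]
Almost all these level sets have dimension at most $n-2$, and \eqref{eq:tame} applies.
\end{proof}

Because of tangencies, the leaves need not be almost parallel on a ball that avoids the singularities. We remedy this by enlarging the singular set.

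\begin{lem}\label{lem:Y}
Fix $j$ and $K,K'\geq1$. For small $r$ there is a definable family of $\pm$-aligned sets $Y_r^\pm\supset S_j^\pm$ with the following property. If $x\in2V$ and $\dist(x,Y_r^\pm)>2K'r$, then $\|H^\pm-H^\pm(x)\|\leq K^{-1}$ on $B(x,K'r)$.
\end{lem}
\begin{proof}
Let $F$ range over the entries of $H^+$, and let $\zeta>0$. Define $Y_r^+$ by adding to $S_j^+$ the sets
\[
\{F\in\zeta\mathbb Z,\quad|\nabla F|\geq r^{-7/8},\quad\dist(\cdot,S_j^+\cup\partial(4V))\geq r\}.
\]
Only finitely many levels occur, since $F$ is bounded. At the added points, Lemma \ref{lem:cos} and Lemma \ref{lem:ric}(c) bound the derivative of $F$ along the stable leaf by $C_jr^{-3/4}$. So the unit conormal to the level set is within $C_jr^{1/8}$ of one that annihilates the leaf. Thus $Y_r^+$ is $+$-aligned for small $r$.

Consider a segment in $B(x,K'r)$. On it, the set $\{|\nabla F|\geq r^{-7/8}\}$ consists of at most $N_j$ intervals, with $N_j$ independent of $r$ and $\zeta$. On each interval $F$ avoids $\zeta\mathbb Z$, so it varies by at most $\zeta$. On the rest of the segment it varies by at most $2K'r^{1/8}$. Choose $\zeta$ small, and then $r$ small.
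\end{proof}

\subsection{Chains}
\begin{prop}\label{prop:H2}
Billiards satisfy (H2).
\end{prop}
\begin{proof}
Given $\vartheta$, we choose constants in the following order, and only then let $r$ be small.
\begin{itemize}
\item $C_1$ is a large constant independent of $\vartheta$. It is such that, by Lemma \ref{lem:leaf}(a), points at distance at least $(C_1-2)r$ from $S_j^\pm$ have good leaves long enough for Lemma \ref{lem:leaf}(c) to apply to pairs at distance $3r$.
\item $L>N$ is such that $\Const e^{-\gamma(L-N)}\leq\vartheta$.
\item $K\geq C_1$ is large, depending on $L$, as required by \eqref{eq:por} below. We set $K'=\Const K$.
\item $L'>N$ is such that $\Const Ke^{-\gamma(L'-N)}\leq\vartheta$.
\end{itemize}
Let $Y^\pm$ be given by Lemma \ref{lem:Y} with $j=L'$. Discard $(x,y)$ if $x$ is within $2K'r$ of both $Y^+$ and $Y^-$, or within $2K'r$ of $\Sigma^+(S_L^+)\cup\Sigma^-(S_L^-)$. By Lemma \ref{lem:double} and \eqref{eq:tame}, the discarded set has $\lambda_r$-measure at most $C_\vartheta r^2$. By symmetry it suffices to treat the remaining pairs with $\dist(x,Y^-)>2K'r$.

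\emph{Sliding.} Every $u\in B(x,r)$ has an $(L',2Kr)$-good unstable leaf, contained in $B(x,K'r)$. For $h\in\bR^{d-1}$ with $|h|\leq Kr$, let $s_hu$ be the point of this leaf with first coordinate $a_u+h$. For fixed $h$ the map $s_h$ is injective. Its Jacobian is $w^-(s_hu)/w^-(u)\in[\frac12,2]$. Let $H=H^-(x)$ and $x_h=x+(h,Hh)$. By Lemma \ref{lem:Y}, $|s_hu-u-(h,Hh)|\leq r$. So $s_hx$ and $s_hy$ lie in $B(x_h,2r)$, at distance at most $3r$ from each other.

\emph{Most slides avoid the future singularities.} Let $f=\dist(\cdot,S_L^+)$, and call $h$ \emph{free} if $f(x_h)\geq C_1r$. Consider the tube formed by the points $x_h+(0,b')$, with $|h|\leq Kr$ and $|b'|\leq r$. It is far from $\Sigma^+(S_L^+)$. So, at almost every point of the tube where $f<(C_1+1)r$, the gradient of $f$ is a unit conormal $\nu$ with $\la\nu_a,\nu_b\ra\geq\sigma$. The gradient of $f$ with respect to $h$ is then $\nu_a+H\nu_b$, and
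\[
|\nu_a+H\nu_b|\geq\la\nu_a+H\nu_b,\nu_b\ra\geq\sigma .
\]
If $h$ is not free, then $f(x_h+(0,b'))<(C_1+1)r$ for all $|b'|\leq r$. Fix a typical $b'$ and use the coarea formula in the variable $h$, together with \eqref{eq:tame}. For $K$ large we get
\begin{equation}\label{eq:por}
\Leb\{h\text{ not free}\}\leq C_L\,r\,(Kr)^{d-2}\leq\tfrac12\Leb\{|h|\leq Kr\}.
\end{equation}

\emph{The chain.} Choose $h$ uniformly among the free vectors, and set
\[
z_0=x,\qquad z_1=s_hx,\qquad z_2=[z_1,z_3],\qquad z_3=s_hy,\qquad z_4=y .
\]
The bracket is formed with the stable leaf of order $L$ and the unstable leaf of order $L'$. By \eqref{eq:por}, the law of $h$ is at most twice the uniform law on the ball. By the bound on the Jacobian of $s_h$, the law of $(z_1,z_3)$ is therefore at most $8r^{-n}\mathbf 1_{\{|z_1-z_3|\leq3r\}}dz_1dz_3$. Together with Lemma \ref{lem:leaf}(c), this gives (i) with a constant independent of $L,K,L'$.

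The points $z_1,z_2$ lie on a stable leaf of order $L$, at distance at most $\Const r$. One of the flights $i\in[L-N,L-1]$ of $z_1$ crosses some $\pi(V)$. By Lemma \ref{lem:ric}(b), the same flight of $z_2$ crosses that chart at distance at most $\Const e^{-\gamma i}r\leq\vartheta r$. The other three links lie on unstable leaves of order $L'$ and have length at most $\Const Kr$. They are treated in the same way, with a flight $-i$, $i\in[L'-N,L'-1]$. Counting the symmetric case, (ii) holds with a set $\cJ_\vartheta$ of at most $4N$ integers.
\end{proof}

\section{Piecewise hyperbolic maps}\label{sec:maps}
Here the derivatives are bounded, and the verification is simpler. We use smooth charts such that the sets $\pi(V)$ cover $X$, so (H1) holds with $N=1$. For (H3) take $z=x$. Indeed, $x$ and $y$ have the same symbols on $[-m,m]$, unless some $T^jx$ with $|j|\leq m$ is within $\Const^mr$ of the boundary of the partition.

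\begin{lem}
The maps of Section \ref{sec:pw} satisfy (H2).
\end{lem}
\begin{proof}
Pull back $S^+$ by the finitely many compositions of extended branches. This shows that the singularities of $T^j$ lie in a finite union $Y_j^+$ of compact subsets of $C^2$ hypersurfaces. By (M2) and (M3), their tangent spaces contain stable planes. The same holds for $T^{-j}$, with sets $Y_j^-$ and unstable planes. Stable and unstable planes are uniformly transversal. So the hypersurfaces of $Y_j^+$ are uniformly transversal to those of $Y^-_j$, and to all unstable planes.

Choose $L,K,L'$ in the same order as in Proposition \ref{prop:H2}, with $K'=\Const K$. Discard the points $x$ within $2K'r$ of both $Y_{L'}^+$ and $Y_{L'}^-$. By transversality they have measure at most $C_\vartheta r^2$. Suppose, by symmetry, that $x$ is far from $Y_{L'}^-$.

Tile the chart by cubes of side $Kr$, and let $x_0$ be the centre of the tile containing $x$. Let $E^u$ be the image under $DT^{L'}$ of a fixed unstable plane at $T^{-L'}x_0$. On the scale $Kr$, the hypersurfaces of $Y_L^+$ are flat up to $O(r^2)$ and transversal to $E^u$. So, if $K$ is large depending on $L$, at least half of the vectors $h\in E^u$ with $|h|\leq Kr$ satisfy $\dist(x+h,Y_L^+)\geq C_1r$. Choose $h$ uniformly among them.

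Next tile the chart by cubes of side $r$, and let $x_1$ be the centre of the tile containing $x+h$. Let $E^s$ be the preimage under $DT^L$ of a fixed stable plane at $T^Lx_1$. Set
\[
z_1=x+h,\qquad z_3=y+h,\qquad\{z_2\}=(z_1+E^s)\cap(z_3+E^u).
\]
For fixed $x_0,x_1$ these maps are linear, with uniformly transversal planes. The contributions of different tiles overlap a bounded number of times. This gives (i), with a constant independent of $L,K,L'$.

The map $T^L$ is $C^2$ on a ball of radius comparable to $C_1r$ around $x_1$. By Taylor's formula it sends $z_1,z_2$ to points at distance at most $\Const\theta^Lr+C_Lr^2$. Likewise $T^{-L'}$ sends each of the other links to a pair at distance at most $\Const\theta^{L'}Kr+C_{L'}K^2r^2$. This gives (ii) for small $r$.
\end{proof}

\begin{lem}
The maps of Section \ref{sec:pw} satisfy (H4). H\"older functions and bounded $BV$ functions are admissible.
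\end{lem}
\begin{proof}
On each element of the partition choose smooth coordinates $(x^u,x^s)$ such that the level sets of $x^u$ are tangent to $C^s$ and those of $x^s$ to $C^u$. Set $a^+(x)=x^u(T^{3m}x)$ and $a^-(x)=x^s(T^{-3m}x)$. Since the partition is fine, the difference of two orbits with the same symbols obeys a linear recursion that satisfies the cone conditions (M2). Hence the word on $[-3m,3m]$ and the points $a^\pm$ determine $x$. Moreover, two orbits with the same word on $[-m,m]$ are $\Const\theta^{m-|j|}$-close at time $j$. Admissibility follows from this, as it did for billiards.

Outside an event of probability $O(m\theta^{m/2})$, the orbits of $x$ and $y$ stay at distance at least $\theta^{m/2}$ from the boundary of the partition for $|j|\leq3m$. By the graph transform \cite[Section 6.2]{KH}, the level sets of $a^+$ and $a^-$ through $x$ and $y$ then contain discs of radius $\theta^{m/2}/\Const$ and bounded curvature. These discs are uniformly contracted in the future and in the past respectively. So $z=[x,y]$ and $z'=[y,x]$ are defined. The point $z$ follows $x$ for $j\geq0$, and $y$ for $j\leq0$, within $\Const\theta^m$. For $z'$ the roles of $x$ and $y$ are exchanged.

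Let $E_j(x)$ be the image at $T^jx$ of the plane tangent to $\{x^s=\text{const}\}$ at $T^{-3m}x$. Since $T$ preserves $\mu$, the density $w$ of $\mu$ in the coordinates $a^\pm$ is, up to a factor at each end, the inverse of the product of the Jacobians of $T$ along the planes $E_j$. So $\ln w$ is a sum of $6m+1$ uniformly Lipschitz functions of $(T^jx,E_j(x))$. The action on unstable planes is Lipschitz in the base point, and contracts at a uniform exponential rate. Therefore $E_j(z)$ is within $\Const\theta^{m/2}$ of $E_j(y)$ for $j\leq0$, and of $E_j(x)$ for $j\geq0$, and symmetrically for $z'$. Thus $w(x)w(y)=(1+O(m\theta^{m/2}))w(z)w(z')$, and we conclude as for billiards.
\end{proof}

\appendix
\section{Trajectories: regularity properties}\label{app:traj}
We recall the linearized dynamics \cite{SC,BCST03}. A variation of a trajectory is described by its transversal displacement $J(t)\in v^\perp$, and we identify the spaces $v_i^\perp$ through the reflections. On each flight $J$ is affine. At collision $i$ the derivative $J'$ jumps by $K_iJ$, where
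\begin{equation}\label{eq:kick}
\la K_iJ,J\ra=2c_i\la\Theta_i\dot q_i,\dot q_i\ra,\qquad\dot q_i=J+c_i^{-1}\la J,n_i\ra v_{i-1}.
\end{equation}
Here $\Theta_i>0$ is the shape operator and $\dot q_i$ is the variation of $q_i$. Thus $K_i\geq\Const^{-1}c_i$. Also $K_i=G_i/c_i$, where $G_i\geq0$ is a bounded Lipschitz function of $q_i$, of $v_{i-1}$ and of the frame used on $v_{i-1}^\perp$.

\begin{proof}[Proof of Lemma \ref{lem:ric}]
For variations that fix $a^+$ we have $J'=-BJ$, with $B$ symmetric. Going backwards in time from $B^{-1}=0$ at $a^+$,
\begin{equation}\label{eq:riccati}
B^{-1}\mapsto B^{-1}+\tau_i\ \text{ along flight }i,\qquad B\mapsto B+K_i\ \text{ at collision }i .
\end{equation}
Within a bounded time from any instant there is either the endpoint or a collision with cosine at least $c_*$. Hence $B\geq\Const^{-1}$ everywhere, and $|J|$ decreases exponentially in time. It therefore decreases exponentially in the number of collisions as well. At a chart, $B\leq\rho_0^{-1}$. Moreover $H^+=P^tBP$, where $P$ is the projection from $e^\perp$ to $v^\perp$. This proves (a) and (b). The bounds in (a) hold equally for variations that focus at a collision point.

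Let $\tau_0$ be measured from the chart, let $\tau_j$ be the length of the prolonged flight, and let $c^+$ be the cosine of the angle at $a^+$. Let $B_i$ be the value of $B$ at the end of flight $i$. By invariance of the volume, $w^+$ is the Jacobian of the tangential velocity at $a^+$ with respect to $a$. That is,
\begin{equation}\label{eq:w}
w^+=\la v,e\ra\,c^+\,\tau_j^{1-d}\prod_{i=0}^{j-1}\det(1+\tau_iB_i)^{-1}.
\end{equation}

Now regard $\tau_i\geq0$, $c_i\geq c$ and $G_i\geq0$ as free bounded parameters in \eqref{eq:riccati}, and let them vary with speed at most one. Up to the start of the last flight we have $\|B\|\leq\Const j/c$ and $\|B^{-1}\|\leq\Const j$. Put $\beta=\|B^{-1/2}\dot BB^{-1/2}\|$, which is unchanged when $B$ is replaced by $B^{-1}$. A flight increases $\beta$ by at most $|\dot\tau_i|\,\|B\|$, with $B$ evaluated at its start. A collision increases it by at most $c^{-1}(|\dot c_i|+\|\dot G_i\|\,\|B^{-1}\|)$. Hence $\beta\leq\Const j^2/c$. The derivative of $\ln\det(1+\tau_iB_i)$ is at most $d(|\dot\tau_i|\,\|B_i\|+\beta)$. So the value of $B$ at the chart, and the logarithm of the product in \eqref{eq:w}, vary with speed at most $\Const j^3/c$.

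For a unit speed motion along the leaf, $\la J,J'\ra$ increases from at least $-\Const$ to $0$. So $\la K_iJ,J\ra\leq\Const$, and \eqref{eq:kick} gives $|\dot q_i|\leq\Const c^{-1/2}$. Since $v_i$ is the reflection of $v_{i-1}$, the velocities and the frames vary with speed at most $\Const jc^{-1/2}$. The same bound then holds for $\tau_i,c_i,G_i$ and $c^+$. This proves (c).

For (d), let $B_x,B_y$ be the values of $B$ at the start of flight $l$ for the two orbits. Run \eqref{eq:riccati} backwards from $B_y$, first with the parameters of $y$ and then with those of $x$. Interpolating linearly, the above estimate shows that the results differ by at most $\Const j^{\Const}\epsilon/c$. Next keep the parameters of $x$, and compare the solutions $B,\widetilde B$ that start from $B_x,B_y$. If $J'=-BJ$ and $\widetilde J'=-\widetilde B\widetilde J$, then $\la(B-\widetilde B)J,\widetilde J\ra$ is constant in time. As $|J|$ decreases exponentially and $|\widetilde J|$ decreases, the results differ by at most $\Const e^{-\gamma l}j/c$.
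\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cos}]
We may assume that $c_i\leq\frac12$. Put $s=(1-c_i^2)^{1/2}$. Consider the variation that vanishes at the chart and equals the unit vector $J=s^{-1}(n_i+c_iv_{i-1})$ just before collision $i$. The function $|J(t)|$ is convex and vanishes at $t=0$. Hence $|J'(0)|\leq\rho_0^{-1}$, and $\la J,J'\ra\geq0$ before the collision. By \eqref{eq:kick}, $\dot q_i=(sc_i)^{-1}u$, where $u=v_{i-1}+c_in_i$ has length $s$. Differentiating $c_i=-\la n_i,v_{i-1}\ra$, we get
\[
\dot c_i=-(sc_i)^{-1}\la\Theta_iu,u\ra-s\la J,J'\ra\leq-(\Const c_i)^{-1}.
\]
We have thus found a bounded smooth vector field on $\{c_i\leq\frac12\}\setminus S_i^+$ along which $c_i^2$ decreases with speed at least $\Const^{-1}$. Its integral curve must reach $S_i^+\cup\partial(4V)$ within a time $\Const c_i^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Use primes for the second trajectory, and write $\Delta q_i=q_i-q_i'$, and so on. Set
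\[
I_i^-=\la\Delta q_i,\Delta v_{i-1}\ra,\quad I_i^+=\la\Delta q_i,\Delta v_i\ra,\quad u_i=\tfrac12(v_i+v_i'),\quad\bar\tau_i=\tfrac12(\tau_i+\tau_i').
\]
We have $u_i\perp\Delta v_i$ and $\Delta q_{i+1}-\Delta q_i=\Delta\tau_iu_i+\bar\tau_i\Delta v_i$. By the law of reflection and uniform convexity,
\begin{equation}\label{eq:mono}
\begin{split}
I_i^+-I_i^-&=2c_i\la\Delta q_i,n_i\ra+2c_i'\la-\Delta q_i,n_i'\ra\geq\Const^{-1}(c_i+c_i')|\Delta q_i|^2,\\
I_{i+1}^--I_i^+&=\bar\tau_i|\Delta v_i|^2 .
\end{split}
\end{equation}
Both summands in the first line are nonnegative. So $I$ is nondecreasing and bounded. If the endpoints $a^\pm$ coincide, then $I$ vanishes at both ends, and the trajectories coincide. This proves the last claim.

Let $k<l<k+N$ be two collisions of the first trajectory with cosines at least $c_*$, separated by a time at least one. Let $\mathcal E=I_l^+-I_k^-$. We claim that
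\begin{equation}\label{eq:sv}
|I_k^-|\leq\Const\mathcal E .
\end{equation}
Let $\Delta t_i$ be the difference of the collision times. Put $R_i^+=\la\Delta q_i,u_i\ra-\Delta t_i$ and $R_i^-=\la\Delta q_i,u_{i-1}\ra-\Delta t_i$, and choose the origins of time so that $R_k^+=0$. Then
\[
R_{i+1}^--R_i^+=-\tfrac14\Delta\tau_i|\Delta v_i|^2,\qquad R_i^+-R_i^-=\la\Delta q_i,c_in_i+c_i'n_i'\ra .
\]
By \eqref{eq:mono}, each of these is bounded in absolute value by the corresponding increment of $I$. So $|R_i^+|\leq\mathcal E$ for $k\leq i\leq l$. Next let $F_i=|\Delta q_i|^2-(\Delta t_i)^2$. A direct computation gives, for $k\leq i<l$,
\[
F_{i+1}-F_i=2\Delta\tau_iR_i^++2\bar\tau_iI_i^++\tau_i\tau_i'|\Delta v_i|^2=2\bar\tau_iI_k^-+O(\mathcal E).
\]
For $i=k,l$ we have $|\Delta q_i|^2\leq\Const\mathcal E$ and $|\Delta t_i|\leq|\Delta q_i|+\mathcal E$. Hence $F_k,F_l=O(\mathcal E)$. Summing over $i$, and using $\sum\bar\tau_i\geq\frac12$, proves \eqref{eq:sv}.

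By monotonicity and \eqref{eq:sv}, $|I_j^+|\leq\Const(I_{j+N}^+-I_j^+)$, and similarly $|I_{-j}^-|\leq\Const(I_{-j}^--I_{-j-N}^-)$. So $W_j=I_j^+-I_{-j}^-$ satisfies $W_j\leq\Const(W_{j+N}-W_j)$ for $j+N<m$. As $W$ is bounded, $W_j$ is exponentially small in $m$ for $j\leq m/2+N$. Now \eqref{eq:mono} bounds $\Delta q_i$. It also bounds $\Delta v_i$ on the flights that meet $Q_0$, which have length at least $\rho_0$. The other velocities are obtained from these by at most $N$ reflections.
\end{proof}

\begin{thebibliography}{BCST03}
\bibitem[BL]{BL} W. Bahsoun, C. Liverani, \emph{Anosov diffeomorphisms, anisotropic BV spaces and regularity of foliations}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[BG]{BG} V. Baladi, S. Gou\"ezel, \emph{Banach spaces for piecewise cone-hyperbolic maps}, J. Mod. Dyn. 4 (2010), 91--137.
\bibitem[BCST02]{BCST02} P. B\'alint, N. Chernov, D. Sz\'asz, I. P. T\'oth, \emph{Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem}, Ann. Henri Poincar\'e 3 (2002), 451--482.
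\bibitem[BCST03]{BCST03} P. B\'alint, N. Chernov, D. Sz\'asz, I. P. T\'oth, \emph{Geometry of multi-dimensional dispersing billiards}, Ast\'erisque 286 (2003), 119--150.
\bibitem[BT08]{BT08} P. B\'alint, I. P. T\'oth, \emph{Exponential decay of correlations in multi-dimensional dispersing billiards}, Ann. Henri Poincar\'e 9 (2008), 1309--1369.
\bibitem[BT12]{BT12} P. B\'alint, I. P. T\'oth, \emph{Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard}, Nonlinearity 25 (2012), 1275--1297.
\bibitem[BSC]{BSC} L. A. Bunimovich, Ya. G. Sinai, N. I. Chernov, \emph{Statistical properties of two-dimensional hyperbolic billiards}, Uspekhi Mat. Nauk 46:4 (1991), 43--92.
\bibitem[BFK]{BFK} D. Burago, S. Ferleger, A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998), 695--708.
\bibitem[CCL]{CCL} G. Canestrari, S. Chen, C. Liverani, \emph{Sinai billiards and the Lorentz gas in dimension three}, arXiv:2612.34990.
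\bibitem[Ch94]{Ch94} N. Chernov, \emph{Statistical properties of the periodic Lorentz gas. Multidimensional case}, J. Stat. Phys. 74 (1994), 11--53.
\bibitem[Ch95]{Ch95} N. Chernov, \emph{Limit theorems and Markov approximations for chaotic dynamical systems}, Probab. Theory Related Fields 101 (1995), 321--362.
\bibitem[Ch99]{Ch99} N. Chernov, \emph{Statistical properties of piecewise smooth hyperbolic systems in high dimensions}, Discrete Contin. Dyn. Syst. 5 (1999), 425--448.
\bibitem[DMV]{DMV} J. Dedecker, F. Merlev\`ede, D. Voln\'y, \emph{On the weak invariance principle for non-adapted sequences under projective criteria}, J. Theoret. Probab. 20 (2007), 971--1004.
\bibitem[DST]{DST} J. De Simoi, I. P. T\'oth, \emph{An expansion estimate for dispersing planar billiards with corner points}, Ann. Henri Poincar\'e 15 (2014), 1223--1243.
\bibitem[DM]{DM} L. van den Dries, C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.
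\bibitem[Ha]{Ha} E. J. Hannan, \emph{The central limit theorem for time series regression}, Stochastic Process. Appl. 9 (1979), 281--289.
\bibitem[KH]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem[LW]{LW} C. Liverani, M. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported 4 (1995), 130--202.
\bibitem[LP]{LP} T. L. Loi, P. Phien, \emph{Bounds of Hausdorff measures of tame sets}, arXiv:1204.5744.
\bibitem[NT]{NT} P. N\'andori, I. P. T\'oth, \emph{Explicit examples of dispersing billiards on the torus with finite horizon and no corner points}, arXiv:2612.15017.
\bibitem[Na]{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.
\bibitem[Sa]{Sa} D. P. Sanders, \emph{Deterministic diffusion in periodic billiard models}, Ph.D. thesis, arXiv:0808.2252.
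\bibitem[SC]{SC} Ya. G. Sinai, N. I. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42:3 (1987), 181--207.
\bibitem[YC]{YC} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\bibitem[Yo]{Yo} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998), 585--650.
\bibitem[Zw]{Zw} R. Zweim\"uller, \emph{Mixing limit theorems for ergodic transformations}, J. Theoret. Probab. 20 (2007), 1059--1071.
\end{thebibliography}

\end{document}
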